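# Embeddability is undecidable in codimension two and in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a $(d-2)$-dimensional complex embeds piecewise linearly in $\mathbb R^d$, for any fixed $d\ge5$. The same holds for 3-complexes, and for compact 4-manifolds, in $\mathbb R^4$. For $d\ge5$ we also reduce Hilbert's tenth problem over $\mathbb Q$ to embeddability in every dimension outside the metastable range. The codimension-two result rests on a 2-complex that forces a linking number to be exactly $\pm1$ in $\mathbb R^4$. A suspension theorem for links carries this rigidity to higher dimensions.

## 1. Introduction

For fixed $k\le d$, the problem $\mathrm{EMBED}_{k\to d}$ asks whether a finite simplicial complex of dimension at most $k$ has a piecewise linear (PL) embedding in $\mathbb R^d$.

### Previous results

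- The problem is decidable for $d\le3$. The case $d=3$ is due to Matoušek, Sedgwick, Tancer and Wagner [MSTW].
- It is decidable in the metastable range $2d\ge3k+3$, by the Haefliger–Weber theorem and the work of Čadek, Krčál and Vokřínek [CKV].
- Matoušek, Tancer and Wagner [MTW] proved it NP-hard in all remaining cases, and undecidable for $d\ge5$ and $k\in\{d-1,d\}$. Their undecidability proof uses unrecognizability of the $d$-sphere, which is unknown for $d=4$.

Filakovský, Wagner and Zhechev [FWZ] claimed undecidability for most pairs outside the metastable range with $d\ge8$. A. Skopenkov [ASk] found a gap: their proof needs a linking number to be $\pm1$, but shows only that it is odd. He restated the claim, for $8\le d\le(3k+1)/2$, as a conjecture.

Karasev and Skopenkov [KS] showed that almost embeddings of the standard gadget realize every odd linking number. They asked whether linking number $\pm1$ can always be avoided. They also proposed a repair, conditional on a Diophantine conjecture and on a realization statement for embeddings.

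To my knowledge, decidability was open in every non-metastable case with $d\ge4$ other than those settled in [MTW].

### New results

**Theorem A.** $\mathrm{EMBED}_{(d-2)\to d}$ is undecidable for every $d\ge5$.

**Theorem B.** $\mathrm{EMBED}_{3\to4}$ and $\mathrm{EMBED}_{4\to4}$ are undecidable. Moreover, no algorithm decides whether a compact connected orientable triangulated 4-manifold, with boundary a union of 3-tori, embeds in $S^4$. The last statement holds for smooth, PL and topological embeddings.

**Theorem C.** Let $d\ge5$ and $2d\le3k+2$. From an integer polynomial one can compute a complex of dimension at most $k$ that PL embeds in $\mathbb R^d$ if and only if the polynomial has a rational zero.

**Theorem D.** For every $k\ge2$ there is a $k$-complex, PL embeddable in $\mathbb R^{k+2}$, containing a circle and a disjoint $k$-sphere whose linking number is $\pm1$ in every PL embedding in $\mathbb R^{k+2}$.

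Theorem D answers the question of [KS] negatively for embeddings in codimension two. The only undecidability result used in Theorems A and B is that of Hilbert's tenth problem over $\mathbb Z$ [Ma].

A recent preprint [O, Theorem 1.1] states that no algorithm decides whether an integer polynomial has a rational zero. I have not verified its proof, and use it only in the following consequence of Theorems B and C.

**Corollary** (using [O]). For $(k,d)\ne(2,4)$, the problem $\mathrm{EMBED}_{k\to d}$ is decidable if and only if $d\le3$ or $2d\ge3k+3$.

This includes the conjecture of [ASk]. The case $(2,4)$ remains open.

### Method and credit

M. Skopenkov [MSk] classifies links by suspending one component, including the other, and proving that links can be desuspended. We apply this operation to links inside complexes. Desuspension lets us prove a restriction on linking numbers in $S^4$, where two different 2-spheres supply local coefficient systems, and then use it in every higher dimension.

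Our gadgets start from those of van Kampen [vK] and Segal–Spież [SS]. Encoding quadratic equations by products in homotopy or cohomology goes back to [CKMVW] and was applied to embeddings in [FWZ].

The proof of Theorem B is independent of suspension. It combines Dehn filling, used for NP-hardness in $\mathbb R^3$ in [dMRST], with the handle constructions of Markov and Andrews–Curtis [AC] and an Adian–Rabin argument modelled on Higman's group. Its encoding of multiplication follows an idea of Büchi and Senger for word equations.

## 2. Conventions

Polyhedra are compact, and embeddings are PL unless stated otherwise. They need not be locally flat. None of our instances is a $d$-sphere, so we may replace $\mathbb R^d$ by $S^d$. Homology has integer coefficients by default.

We use standard PL topology [RS], including the following form of general position.

**(GP)** Let $Q$ be a PL $d$-manifold and $(X,X_0)$ a polyhedral pair with $2\dim(X\setminus X_0)<d$. If an embedding $X_0\to\partial Q$ extends to a map $X\to Q$, then it extends to an embedding $X\to Q$.

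A *system* is a finite list of equations in $\xi_1,\dots,\xi_n$ of the forms
$$\xi_i=1,\qquad \xi_i+\xi_j=\xi_h,\qquad \xi_i\xi_j=\xi_h.$$
Naming intermediate values converts any polynomial equation into a system, preserving solvability over $\mathbb Z$ and over $\mathbb Q$. Thus integer solvability of systems is undecidable.

## 3. Forcing linking numbers

### 3.1 Suspension

For polyhedra $F\subset G$, put
$$\Sigma_FG=(o_+*G)\cup(o_-*F).$$
This contains $G$ and the suspension $\Sigma F$.

Suppose that $F$ is a $(d-l-1)$-sphere and $\gamma\subset G$ is a disjoint $l$-sphere. Let $\Lambda_d(G,F,\gamma)$ be the set of values $|\operatorname{lk}(f\gamma,fF)|$ over all embeddings $f:G\to S^d$.

**Lemma 1 (suspension theorem).** The polyhedron $\Sigma_FG$ embeds in $S^{d+1}$ if and only if $G$ embeds in $S^d$. For spheres $F,\gamma$ as above,
$$\Lambda_{d+1}(\Sigma_FG,\Sigma F,\gamma)=\Lambda_d(G,F,\gamma).$$

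*Proof.* An embedding in the equator extends conically to the two poles, and the linking number is preserved up to sign.

Conversely, suppose $\Sigma_FG\subset S^{d+1}$. The boundary of a small PL ball about $o_+$ meets $(o_+*G,\,o_+*F,\,o_+*\gamma)$ in a PL copy $(G',F',\gamma')$ of $(G,F,\gamma)$. This embeds $G$ in a $d$-sphere.

The cycles $\gamma$ and $\gamma'$ are homologous in $(o_+*\gamma)\setminus\{o_+\}$, which misses $\Sigma F$. Compute $\operatorname{lk}(\gamma',\Sigma F)$ using a chain bounded by $\gamma'$ in the small $d$-sphere. Since $\Sigma F$ crosses that sphere in a product collar of $F'$, the result is $\pm\operatorname{lk}(\gamma',F')$. ∎

Taking $F=\varnothing$ gives the familiar reduction of $\mathrm{EMBED}_{k\to d}$ to $\mathrm{EMBED}_{(k+1)\to(d+1)}$.

### 3.2 Three discs

A PL disc can meet a sphere in a single point of arbitrary multiplicity. This caused the gap in [FWZ]. Two discs with a common boundary can also do so, as the suspension of a classical link shows. Three discs cannot.

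**Lemma 2.** Let $S\subset S^4$ be a PL 2-sphere. Let $D_1,D_2,D_3\subset S^4$ be PL discs with common boundary $c$ and disjoint interiors. Suppose each $D_j$ meets $S$ in exactly one point $v_j\in\operatorname{int}D_j$. Then $|\operatorname{lk}(c,S)|\le1$.

*Proof.* Put $n=\operatorname{lk}(c,S)$. Suppose that $n\ne0$ and that a prime $p$ divides $n$. Let $\zeta$ be a primitive $p$-th root of unity and $s$ an indeterminate. We use three facts about rank one local systems. All spaces and pairs to which we apply them have finite homotopy type.

(i) *If a pair with coefficients in a domain becomes acyclic after base change to some field, then it is acyclic over the fraction field.* Indeed, specialization cannot increase the ranks of the boundary matrices.

(ii) *A homology circle $X$ is acyclic over $\mathbb Q(\zeta)$ if a generator of $H_1(X)$ acts by $\zeta$. It is acyclic over $\mathbb F_p(s)$ if a generator acts by $s$.* This is clear for $S^1$. In general, choose a homology equivalence $S^1\to X$. Apply (i) to its mapping cylinder pair, using $\mathbb Z[\zeta]\to\mathbb F_p$, $\zeta\mapsto1$, or $\mathbb F_p[s^{\pm1}]\to\mathbb F_p$, $s\mapsto1$.

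(iii) *Let $U\subset S^4$ be open with $H_*(U;\mathcal L)=0$, and let $Z$ be the intersection of $U$ with a polyhedron. Then*
$$H_i(U\setminus Z;\mathcal L)\cong H_{i+1}(U,U\setminus Z;\mathcal L)\cong H_c^{3-i}(Z;\mathcal L).$$
This is Poincaré–Lefschetz duality. It is natural for inclusions of such open sets.

Put
$$\Theta=D_1\cup D_2\cup D_3,\qquad A=D_1\cup D_2,\qquad C=S^4\setminus(S\cup\Theta).$$
Choose small disjoint open conical balls $B_j$ about the points $v_j$, and put $E_j=B_j\cap C$. Give $C$ the local system over $R=\mathbb Z[\zeta][s^{\pm1}]$ in which a loop $g$ acts by
$$\zeta^{\operatorname{lk}(g,S)}\,s^{\operatorname{lk}(g,A)}.$$
We use three fields: $\mathbb K=\operatorname{Frac}R$; the field $k_1=\mathbb Q(\zeta)$, with $s\mapsto1$; and $k_2=\mathbb F_p(s)$, with $\zeta\mapsto1$. Let $e_j$ be the total dimension of $H_*(E_j;\mathbb K)$.

*Step 1: $e_2=e_3$.* Over $k_1$ the local system extends to $S^4\setminus S$. This space and the spaces $B_j\setminus S$ are homology circles, with first homology generated by meridians of $S$. They are acyclic by (ii).

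We have $\Theta\setminus S\cong S^1\times T$, where $T$ is the open cone on three points. The local system is trivial there because $\zeta^n=1$. The part lying in $B_j$ is $S^1\times T_j$, where $T_j$ is an open end of the $j$-th leg. By (iii), the map $H_*(E_j;k_1)\to H_*(C;k_1)$ is identified with
$$H_c^{3-*}(S^1\times T_j;k_1)\longrightarrow H_c^{3-*}(S^1\times T;k_1).\tag{1}$$

The compactly supported cohomology of $T$ is concentrated in degree one. It is $k_1^3$ modulo the diagonal, and the three ends supply the three coordinate vectors. Any two of them form a basis. Hence
$$H_*(C,E_i\sqcup E_j;k_1)=0\qquad(i\ne j).$$
By (i), the same holds over $\mathbb K$. Therefore $e_1+e_2=e_1+e_3$.

*Step 2: $e_3=2$.* The ball $B_3$ misses $A$, so the monodromy on $E_3$ does not involve $s$. Thus $e_3=\dim H_*(E_3;k_1)$, which equals 2 by the description in (1).

*Step 3: $e_2=0$.* Over $k_2$ the local system extends to $B_2\setminus A$, which is acyclic by (ii). We obtain $E_2$ from this space by removing the open annulus $(S\cap B_2)\setminus\{v_2\}$.

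The core of this annulus links $A$ with the local intersection multiplicity at $v_2$. That multiplicity is $\pm n$, since $v_2$ is the only point of $D_2\cap S$. So the monodromy of the annulus is $s^{\pm n}\ne1$, and its compactly supported cohomology vanishes. By (iii), $H_*(E_2;k_2)=0$. By (i), $e_2=0$.

The three steps are contradictory. ∎

### 3.3 The gadgets

**Lemma 3.** For $l\ge1$ there is an $(l+1)$-dimensional polyhedron $G$, containing disjoint spheres $F^{l+1}$ and $\gamma^l$, such that $\Lambda_{2l+2}(G,F,\gamma)$ is a nonempty set of odd numbers. For $l=1$ it can be taken to be $\{1\}$.

*Proof.* Put $m=l+1$, and let $\Delta$ be the $m$-skeleton of the $(2m+2)$-simplex. Van Kampen's theorem [vK] says that a generic PL map $\Delta\to\mathbb R^{2m}$ has an odd total number of crossings between disjoint $m$-simplices.

There is a generic linear map with exactly one double point (compare [SS]). Send the vertices to the vertices $e_0,\dots,e_{2m}$ of a simplex and to two generic interior points $x,y$, with barycentric coordinates $x_j,y_j$. Double points correspond to omitting one vertex so that the Radon partition of the others has equal parts. Omitting $x$ or $y$ does not give equal parts. Omitting $e_i$ gives the dependence
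$$y_ix-x_iy=\sum_{j\ne i}(y_ix_j-x_iy_j)e_j.$$
This has equal parts exactly when $x_i/y_i$ is the median of the ratios $x_j/y_j$.

Let $\sigma,\tau$ be the two simplices that cross. Let $\delta\subset\operatorname{int}\sigma$ be a small $m$-simplex around the crossing. Put $G=\Delta\setminus\operatorname{int}\delta$ and $\gamma=\partial\delta$. Let $F\supset\tau$ be the $m$-sphere formed by the simplices disjoint from $\sigma$. Then $G$ embeds.

Given any embedding of $G$, extend it to a map on $\delta$ and perturb to general position. The crossings counted by van Kampen's theorem are exactly those of $\delta$ with $F$. So the linking number is odd.

For $l=1$, enlarge $G$ by three cones $\gamma*v_j$. Here $v_1,v_2,v_3\in\tau$ are distinct points close to, but different from, the crossing. In the linear model, $\sigma$ and $\tau$ lie in complementary planes. So these cones meet each other only in $\gamma$, and the $j$-th meets the old $G$ only in $\gamma\cup\{v_j\}$. The enlarged polyhedron therefore embeds. In every embedding, its odd linking number is $\pm1$ by Lemma 2. ∎

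**Proof of Theorem D.** Apply Lemma 1 a total of $k-2$ times to the case $l=1$ of Lemma 3. ∎

We need the gadgets in the following form.

**Lemma 4.** Let $l\ge1$ and $d\ge2l+3$. There is a polyhedron $A$ of dimension $d-l-1$, containing disjoint spheres $F^{d-l-1}$ and $\gamma^l$, with these properties.

1. The sphere $\gamma$ is null-homologous in $A$.
2. In every embedding in $S^d$, the number $\operatorname{lk}(\gamma,F)$ is odd. It is $\pm1$ if $l=1$.
3. Let $N$ be a regular neighbourhood of any PL $l$-sphere in $S^d$. Then $A$ embeds in $S^d$ so that $A\cap N=\gamma\subset\partial N$ and $\gamma\to N$ is a homotopy equivalence.

*Proof.* Suspend the gadget of Lemma 3 a total of $d-2l-2\ge1$ times. Call the result $G'$ and its $l$-sphere $\gamma_0$. In the suspended embedding, the last lower cone $o_-*\gamma_0$ meets $G'$ only in $\gamma_0\cup\{o_-\}$. Hence $G'\cup(\gamma_0\times[0,2])$, attached along $\gamma_0\times0$, embeds in $S^d$.

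A small derived neighbourhood of $\gamma_0\times2$ meets this polyhedron in a collar, which we may parametrize as $\gamma_0\times[1,2]$. Put $A=G'\cup(\gamma_0\times[0,1])$ and $\gamma=\gamma_0\times1$. This gives (3) for one $N$, and hence for all $N$, by unknotting and uniqueness of regular neighbourhoods. The upper cone gives (1), and Lemma 1 gives (2). ∎

## 4. Frames

In Sections 4 and 5 we fix either
$$(l,k,d)=(1,3,5)\qquad\text{or}\qquad(l,k,d)=(l,2l,3l+1),\quad l\ge2.$$
In both cases $k=d-l-1$. We first build the part of the complex that does not depend on the equations.

**Lemma 5.** There are a compact connected PL $d$-manifold $Q\subset S^d$, disjoint oriented $l$-spheres $\gamma_1,\gamma_2\subset\partial Q$, and polyhedra $P_0\subset P\subset S^d$ of dimension at most $k$, such that
$$P\cap Q=\gamma_1\cup\gamma_2,\qquad P_0\cap Q=\varnothing,$$
and the following hold.

**(F1)** For every embedding $f:P\to S^d$ there are classes $u,v\in H^l(S^d\setminus fP_0)$ with
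$$u\smile u=u\smile v=0,\qquad u(f\gamma_2)=v(f\gamma_1)=0.$$
The numbers $u(f\gamma_1)$ and $v(f\gamma_2)$ are odd, and are $\pm1$ if $l=1$.

**(F2)** If $l=1$, the loops $\gamma_1,\gamma_2$ are freely homotopic in $Q$ to elements $\alpha,\beta\in\pi_1Q$ whose commutator is central. If $l\ge2$, then $Q$ is a boundary connected sum of two copies of $S^l\times D^{2l+1}$, and the classes $\alpha,\beta$ of $\gamma_1,\gamma_2$ form a basis of $H_l(Q)$.

*Proof for $l\ge2$.* Place two configurations $(A_i,F_i,\gamma_i,N_i)$ from Lemma 4 in disjoint balls. Join $N_1$ to $N_2$ by a thin 1-handle missing the $A_i$, and call the result $Q$. Put $P=A_1\sqcup A_2$ and $P_0=F_1\sqcup F_2$.

Let $u,v$ be the linking classes of $fF_1,fF_2$. Their values on the $f\gamma_i$ follow from Lemma 4(1) and (2). Their products vanish because Alexander duality gives
$$H^{2l}(S^d\setminus fP_0)\cong H_l(S^{2l}\sqcup S^{2l})=0.$$

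*Proof for $l=1$.* Let $T\subset S^3\subset S^5$ be the standard torus, bounding solid tori $V_1,V_2$ in $S^3$. Let $N_i$ be a regular neighbourhood of $V_i$ in $S^5$. It is also a regular neighbourhood of the core circle. Choose a regular neighbourhood $N_0$ of $T$ inside $\operatorname{int}N_1\cap\operatorname{int}N_2$.

Let $Y$ be the 2-skeleton of the total space of the circle bundle over $T$ with Euler number one. By general position, embed $Y$ in $\operatorname{int}N_0$ in the homotopy class of the bundle projection. Let $Q$ be a regular neighbourhood of $Y$, and let $Q^+\subset\operatorname{int}N_0$ be $Q$ with an outer collar. The Euler class generates $H^2(T)$ and pulls back to zero. Therefore
$$H^2(N_0)\longrightarrow H^2(Q^+)\quad\text{is zero}.\tag{2}$$

The group $\pi_1Q$ is a central extension of $\pi_1T=\mathbb Z^2$, so its commutators are central. Choose $\alpha\in\pi_1Q$ generating $\pi_1N_1$ and trivial in $\pi_1N_2$. Choose $\beta$ with the roles reversed. Since $Y$ has codimension three, these elements are represented, up to free homotopy, by disjoint circles $\gamma_1,\gamma_2\subset\partial Q$.

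Use Lemma 4 to embed gadgets $(A_i,F_i,\gamma_i')$ with $A_i\cap N_i=\gamma_i'$. The two gadgets may intersect each other. Triangulate $S^5$ compatibly with all these sets, and define:

- $P_1$ to be the 3-skeleton of $S^5\setminus\operatorname{int}N_0$;
- $P_0$ to be the 3-skeleton of $S^5\setminus\operatorname{int}Q^+$;
- $P$ to be $P_0$ together with the two collar annuli from $\gamma_1,\gamma_2$ to $\partial Q^+$.

Thus $A_1\cup A_2\subset P_1\subset P_0$. By (2) and Alexander duality, $H_2(P_1)\to H_2(P_0)$ is zero. This is a property of the abstract pair. A second application of duality shows that, for every embedding $f$, the restriction
$$H^2(S^5\setminus fP_1)\longrightarrow H^2(S^5\setminus fP_0)$$
is zero. The linking classes $u,v$ of $fF_1,fF_2$ are defined on $S^5\setminus fP_1$. Their products therefore vanish on $S^5\setminus fP_0$.

Finally, $H_1(N_i\setminus\operatorname{int}Q^+)\cong H_1(N_i)$ by general position. The 2-skeleton of $N_i\setminus\operatorname{int}Q^+$ lies in $P\setminus F_i$. Hence, in $P\setminus F_i$, the circle $\gamma_i$ is homologous to $\pm\gamma_i'$, and $\gamma_{3-i}$ is null-homologous. Lemma 4(2) now gives the required values. ∎

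## 5. Proofs of Theorems A and C

**Proposition 6.** From a system $\mathcal S$ one can compute a complex $K$ of dimension at most $k$ such that:

(a) if $K$ embeds in $S^d$, then $\mathcal S$ has a rational solution, and an integer solution when $l=1$;

(b) if $\mathcal S$ has an integer solution, then $K$ embeds in $S^d$.

### Construction

Use variables $x_0,\dots,x_n$ and $y_0,\dots,y_n$. List the bilinear forms
$$E_j=x_jy_0-x_0y_j\qquad(1\le j\le n).$$
For each equation of $\mathcal S$, add to the list the corresponding form
$$(x_i-x_0)y_0,\qquad (x_i+x_j-x_h)y_0,\qquad\text{or}\qquad x_iy_j-x_hy_0.$$
A solution $\xi$ gives the common zero $x=y=(1,\xi)$. Conversely, a common zero with $x_0y_0\ne0$ gives the solution $\xi_i=x_i/x_0=y_i/y_0$.

Let $Z$ be a wedge of oriented $l$-spheres $a_0,\dots,a_n,b_0,\dots,b_n$. For each listed form $B=\sum B_{ij}x_iy_j$, take a manifold
$$M_B=\mathop{\#}_{i=0}^n(S^l\times S^l).$$
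Its $i$-th summand contains the wedge $c_i\vee c_i'$ of the two factors, oriented so that $c_i\cdot c_i'=1$. Map this wedge to $Z$ by a based map with
$$c_i\mapsto a_i,\qquad c_i'\mapsto\sum_jB_{ij}b_j.$$
For $l=1$, the sum means the word $\prod_jb_j^{B_{ij}}$.

If $l$ is odd, take also a manifold $M_j=S^l\times S^l$ for each $1\le j\le n$. Map its wedge $c\vee c'$ by $c\mapsto2b_j$ and $c'\mapsto b_0$.

Finally, map $\gamma_1$ to $a_0$ and $\gamma_2$ to $b_0$ with degree one. Let $\rho$ be the resulting map to $Z$ from the disjoint union of all the wedges and $\gamma_1,\gamma_2$.

Let $L$ be the simplicial mapping cylinder of $\rho$, with the manifolds attached along their wedges. Put
$$K=P\cup_{\gamma_1\sqcup\gamma_2}L.$$
The polyhedron $P$ is fixed, so $K$ is computable from $\mathcal S$. Its dimension is at most $k$.

### Proof of (a)

Given an embedding, restrict the classes of (F1) to $L$, which misses $P_0$. Put $x_i=u(a_i)$ and $y_j=v(b_j)$. Then $x_0,y_0$ are odd and $u(b_0)=0$.

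On each attached manifold $M$, for $w=u$ or $w=v$, we have
$$0=\pm\langle u\smile w,[M]\rangle=\sum_i\bigl(u(c_i)w(c_i')+(-1)^l\,u(c_i')w(c_i)\bigr).\tag{3}$$
If $l$ is even, take $M=M_{E_j}$ and $w=u$. This gives $2x_0u(b_j)=0$. If $l$ is odd, take $M=M_j$ and $w=v$. This gives $2y_0u(b_j)=0$. In either case, $u(b_j)=0$ for all $j$.

Now (3), with $M=M_B$ and $w=v$, says that $B(x,y)=0$. Thus $\xi_i=x_i/x_0$ solves $\mathcal S$. If $l=1$, then $x_0=\pm1$ and the solution is integral.

### Proof of (b)

Take an integer common zero with $x_0=y_0=1$. Define a based map $\psi:Z\to Q$ by $a_i\mapsto x_i\alpha$ and $b_j\mapsto y_j\beta$, using powers if $l=1$. On $\gamma_1$ and $\gamma_2$, the map $\psi\rho$ is homotopic to the inclusion. It suffices to embed $L$ in $Q$ extending this inclusion.

*The case $l=1$.* Since $[\alpha,\beta]$ is central, the surface relator of $M_B$ maps to $[\alpha,\beta]^{B(x,y)}=1$. The relator of $M_j$ maps to $[\beta^{2y_j},\beta]=1$. So the inclusion of $\gamma_1\cup\gamma_2$ extends to a map $L\to Q$. Since $\dim L=2$ and $\dim Q=5$, (GP) gives the embedding.

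*The case $l\ge2$.* We will place all the attached manifolds in $\partial Q$. For each such manifold $M$, the map $\psi\rho$ determines a homomorphism $h:H_l(M)\to H_l(Q)$.

**Claim.** The manifold $M$ can be identified with the boundary of a boundary connected sum $H$ of copies of $S^l\times D^{l+1}$, in such a way that $h$ factors through $H_l(H)$.

It is enough to find a diffeomorphism $\theta$ of $M$ such that $h\theta_*$ kills one factor in every summand. We then fill those factors with discs.

For $M_B$, regard $M_B$ as the double of $J=\natural_{i=0}^n(S^l\times D^l)$, whose cores are the $c_i$. Handle slides give an orientation-preserving diffeomorphism of $J$ acting on homology by
$$c_0\mapsto c_0,\qquad c_i\mapsto c_i-x_ic_0\quad(i\ge1).$$
Let $\theta$ be its double. It preserves the intersection form. It also preserves the span of the $c_i'$, which is the kernel on homology of the fold map $M_B\to J$. Hence $\theta_*c_0'=\sum_ix_ic_i'$. Therefore
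$$h\theta_*c_i=0\quad(i\ge1),\qquad h\theta_*c_0'=B(x,y)\beta=0.$$

For $M_j$, the integer $l$ is odd. Let $r_p$ denote reflection in $p^\perp$, and fix $e\in S^l$. The diffeomorphism $(p,q)\mapsto(p,r_pr_eq)$ acts by $c\mapsto c\pm2c'$ and $c'\mapsto c'$, because $p\mapsto r_pq$ has degree $\pm2$. A suitable power sends $c$ to $c-2y_jc'$, which $h$ kills. This proves the claim.

Now $\partial Q\cong\#^2(S^l\times S^{2l})$ is stably parallelizable, has dimension $3l$, and satisfies $\pi_l(\partial Q)\cong H_l(Q)$. Realize each homomorphism $H_l(H)\to H_l(Q)$ by a map $H\to\partial Q$.

The manifold $H$ is parallelizable, has an $l$-dimensional spine, and has dimension $2l+1<3l$. The pullback of the tangent bundle of $\partial Q$ is stably trivial of rank greater than $l$, hence trivial. By Hirsch's theorem [Hi], the map is homotopic to an immersion.

By general position, these immersions embed the spines disjointly from one another and from $\gamma_1,\gamma_2$. Shrinking each $H$ towards its spine gives disjoint embeddings, which we approximate by PL embeddings. Their boundaries embed all the manifolds $M$ in $\partial Q$, inducing the prescribed homomorphisms $h$.

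Since $Q$ is $(l-1)$-connected, the restrictions of these embeddings to the wedges are homotopic to $\psi\rho$. So they extend over the mapping cylinder. The cylinder has dimension $l+1$, and $2(l+1)<3l+1$. Thus (GP) embeds $L$ in $Q$. ∎

**Proof of Theorem A.** For $l=1$, the 3-complex $K$ embeds in $S^5$ exactly when $\mathcal S$ has an integer solution. This proves the case $d=5$. Lemma 1 gives all larger $d$. ∎

**Proof of Theorem C.** Given a polynomial $f(t)$ of degree $e$, put
$$f^*(t,w)=z^ef(t/z),\qquad z=1+w_1^2+w_2^2+w_3^2+w_4^2.$$
If $f$ has a rational zero, then $f^*$ has an integer zero, by Lagrange's four-square theorem. If $f^*$ has a rational zero, then so does $f$, because $z>0$.

Apply Proposition 6 to a system for $f^*$. The resulting complex embeds exactly when $f$ has a rational zero. This proves the theorem for $(3,5)$ and for $(2l,3l+1)$ with $l\ge2$.

If $d-k\le2$, take $d-5$ successive cones on the instance for $(3,5)$. Otherwise put $l=d-k-1\ge2$. The inequality $2d\le3k+2$ then says that $k\ge2l$, and we take $k-2l$ successive cones on the instance for $(2l,3l+1)$. ∎

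## 6. Proof of Theorem B

Notation in this section is independent of the preceding ones.

### 6.1 Manifolds and balanced presentations

Let $\Gamma$ be the free product of $r$ copies of $\mathbb Z^2$, with bases $(\alpha_i,\beta_i)$, and a free group of rank $m$. Let $\mathcal R$ be a list of $r+m$ words in its generators.

A *filling* $\varphi$ is a choice of coprime integer pairs $(p_i,q_i)$ for $1\le i\le r$. Substituting
$$\alpha_i=g_i^{p_i},\qquad\beta_i=g_i^{q_i}$$
in $\mathcal R$ gives a presentation $\mathcal P_\varphi$ with $r+m$ generators and $r+m$ relators. Call its group $G_\varphi$.

Call $\mathcal P_\varphi$ *AC-trivial* if its relators can be turned into its generators by repeatedly inverting a relator or multiplying one by a conjugate of another. These moves can replace a relator by any word equal to it modulo the other relators.

Form the interior connected sum
$$W_0=\#^r(T^2\times D^2)\ \#\ \#^m(S^1\times S^3),$$
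whose fundamental group is $\Gamma$. Let $W$ be obtained from $W_0$ by surgery on disjoint circles representing $\mathcal R$, with any framings. As in Markov's construction, a triangulation of $W$ is computable. Its boundary consists of $r$ three-tori $T_i$, and
$$\pi_1W=\Gamma/\langle\!\langle\mathcal R\rangle\!\rangle,\qquad \chi(W)=-2(r+m-1)+2(r+m)=2.$$

**Lemma 7.**

(a) If some $\mathcal P_\varphi$ is AC-trivial, then $W$ embeds smoothly in $S^4$.

(b) If $W$ embeds topologically in $S^4$, then some $G_\varphi$ is trivial.

*Proof.* (a) Choose coordinates on the $i$-th $T^2$ so that the epimorphism $(p_i,q_i):\mathbb Z^2\to\mathbb Z$ is induced by the first projection. Include $S^1\times(S^1\times D^2)$ in $S^1\times S^3$. This embeds $W_0$ in $\#^{r+m}(S^1\times S^3)$, inducing the substitution above.

Consequently $W$ lies in the boundary of a 5-dimensional handlebody whose 1- and 2-handles give $\mathcal P_\varphi$. That handlebody is $D^5$ by the argument of [AC]. The moves are realized by handle slides. Homotopic links in a 4-manifold are isotopic, so after the slides all handles cancel, whatever their framings.

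(b) Shrink $W$ along a collar, so that its boundary is bicollared in $S^4$. Each $T_i$ separates $S^4$ into compact connected manifolds $V_i$ and $V_i'$, with $W\subset V_i'$. The $V_i$ are disjoint, and $S^4=W\cup\bigcup_iV_i$. Mayer–Vietoris gives
$$H^1(T_i)\cong H^1(V_i)\oplus H^1(V_i').$$

Triple cup products on $T_i$ of classes from $V_i$ vanish, since $T_i$ bounds $V_i$. Hence $b_1(V_i)\le2$. Alexander duality gives $b_3(V_i)=0$ and $b_2(V_i)=b_1(V_i')=3-b_1(V_i)$. Therefore
$$\chi(V_i)=4-2b_1(V_i)\ge0.$$
But $\sum_i\chi(V_i)=\chi(S^4)-\chi(W)=0$. So $b_1(V_i)=2$ for every $i$.

Write $T_i=T^2\times\partial D^2$. Both $H^1(V_i)$ and $H^1(T^2)$ are rank two direct summands of $H^1(T_i)=\mathbb Z^3$. Their intersection contains a primitive class. This class gives a homomorphism $\pi_1V_i\to\mathbb Z=\langle g_i\rangle$ that kills $\partial D^2$ and takes coprime values $p_i,q_i$ on $\alpha_i,\beta_i$.

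These pairs define a filling $\varphi$. The resulting maps $\pi_1V_i\to G_\varphi$ agree on the boundary tori with the natural surjection $\pi_1W\to G_\varphi$. By the Seifert–van Kampen theorem, $\pi_1S^4$ surjects onto $G_\varphi$. ∎

### 6.2 Encoding a system

**Lemma 8.** From a system $\mathcal S$ one can compute $(\Gamma,\mathcal R)$ such that:

(a) if $\mathcal S$ has an integer solution, then some $\mathcal P_\varphi$ is AC-trivial;

(b) if some $G_\varphi$ is trivial, then $\mathcal S$ has an integer solution.

*Proof.* We compute inside the trefoil group
$$G_0=\langle\mu,\nu\mid\mu\nu\mu=\nu\mu\nu\rangle.$$
It is torsion-free. The element $\mu$ and the central element $z=(\mu\nu)^3$ generate a copy of $\mathbb Z^2$.

A *gate* consists of a factor $\langle\alpha_i,\beta_i\rangle$ of $\Gamma$ and a relation $\alpha_i=A_i$. Its *input* $A_i$ is a word in $\mu,z$ and the outputs of earlier gates. Its *output* is $\beta_i$. We use the following gates.

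- For each variable $\xi_j$, take three gates with inputs $\mu,z,\mu z$. Call their outputs $X_j,Y_j,Z_j$.
- For each multiplication equation $e:\xi_i\xi_j=\xi_h$, take a gate with input $\mu Y_j$. Call its output $U_e$.

Define *test words* $w_1,\dots,w_N$ by the following table.

| Source | Test word |
|---|---|
| variable $\xi_j$ | $Z_j^{-1}X_jY_j$ |
| $\xi_i=1$ | $X_i\mu^{-1}$ |
| $\xi_i+\xi_j=\xi_h$ | $X_iX_jX_h^{-1}$ |
| $e:\xi_i\xi_j=\xi_h$ | $U_e^{-1}X_iY_h$ |

Suppose each output is assigned to be an integer power of its input in $G_0$. The tests in the first row are trivial exactly when the three exponents for each variable agree. Call the common exponent $\xi_j$. The next two rows express the linear equations. The last row says
$$(\mu z^{\xi_j})^y=\mu^{\xi_i}z^{\xi_h},$$
where $y$ is the exponent of the gate for $e$. This means $y=\xi_i$ and $\xi_i\xi_j=\xi_h$. Thus:

$(*)$ *The exponents can be chosen to make all tests trivial in $G_0$ if and only if $\mathcal S$ has an integer solution.*

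Take $\mu,\nu,a_1,\dots,a_N,b,c$ as the free generators of $\Gamma$, so that $m=N+4$. Write $a=a_1\cdots a_N$. Let $\mathcal R$ consist of the $r$ gate relations and the following $N+4$ relations:
$$\mu\nu\mu=\nu\mu\nu,\qquad w_j^{-1}a_jw_j=a_j^2\quad(1\le j\le N),$$
$$a^{-1}ba=b^2,\qquad b^{-1}cb=c^2,\qquad c^{-1}\mu c=\mu^2.$$

(a) Take $p_i=1$, and let the $q_i$ be the exponents from $(*)$. Modulo the gate and trefoil relations, each $w_j$ is trivial. So its relator can be replaced by $a_j$. The last three relators can then be replaced successively by $b,c,\mu$, and the trefoil relator by $\nu$. Finally, the gate relators can be replaced, in order, by the $g_i$.

(b) Suppose $G_\varphi=1$. Kill $\mu,\nu,a_1,\dots,a_N,b,c$ and abelianize. Only the gate relations remain. Their matrix in the generators $g_i$ is triangular with diagonal entries $p_i$. Hence every $p_i=\pm1$.

After inverting some $g_i$, we may assume all $p_i=1$ and eliminate the $g_i$. Each output is now a power of its input, and each $w_j$ is an element of $G_0$. By $(*)$, it suffices to show that $G_\varphi\ne1$ if some $w_j\ne1$ in $G_0$.

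We use the following consequence of normal forms for amalgams. Let $G$ be torsion-free and $1\ne w\in G$. Then
$$\langle G,x\mid w^{-1}xw=x^2\rangle=G*_{w=t}\langle t,x\mid t^{-1}xt=x^2\rangle.\tag{4}$$
This group is torsion-free, contains $G$, and has $x\notin G$. Moreover, if $1\ne g\in G$ and $\langle g\rangle\cap\langle w\rangle=1$, then $g,x$ freely generate a free group. Indeed, alternating products of their nonzero powers are reduced.

Let $G_1$ be $G_0$ with the generators $a_j$ and their relations adjoined. If $w_j=1$, then $a_j=1$. Otherwise the extension has the form (4). Thus $G_1$ is torsion-free. Also $a\ne1$, since the last nontrivial $a_j$ lies outside the group preceding it. The retraction $G_1\to G_0$ killing all the $a_j$ shows that $\langle\mu\rangle\cap\langle a\rangle=1$. Hence $\mu,b$ freely generate a free subgroup of
$$G_2=\langle G_1,b\mid a^{-1}ba=b^2\rangle.$$

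They also freely generate a free subgroup of
$$G_3=\langle b,c,\mu\mid b^{-1}cb=c^2,\ c^{-1}\mu c=\mu^2\rangle,$$
by (4) applied to $G=\langle b,c\mid b^{-1}cb=c^2\rangle$ with $w=c$ and $g=b$. Therefore $G_\varphi=G_2*_{\langle\mu,b\rangle}G_3$ is nontrivial. ∎

### 6.3 Conclusion

By Lemmas 7 and 8, the manifold $W$ embeds smoothly in $S^4$ if $\mathcal S$ has an integer solution. Otherwise it does not embed even topologically. This proves the statements about 4-manifolds and $\mathrm{EMBED}_{4\to4}$.

For 3-complexes we adapt the skeleton argument of [MTW]. Let $W'$ be $W$ with an outer collar, triangulated with $W$ as a subcomplex. Let $K$ be the 3-skeleton of $W'$. If $\mathcal S$ has an integer solution, then $W'\cong W$ PL embeds in $S^4$, and so does $K$.

Conversely, let $f:K\to S^4$ be a PL embedding, and let $\sigma$ be a 4-simplex of $W$. The set $W'\setminus\sigma$ is connected, and $\partial\tau\setminus\sigma$ is connected for every other 4-simplex $\tau$. Rerouting paths along these boundaries shows that $K\setminus\partial\sigma$ is connected.

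By the weak PL Schoenflies theorem (see [MTW, §2]), the PL sphere $f(\partial\sigma)$ bounds a topological ball on each side. One of these balls, $B_\sigma$, has interior disjoint from $f(K)$. The interiors of the $B_\sigma$ are components of $S^4\setminus f(K)$ with distinct frontiers, so they are disjoint.

Extend $f$ over each $\sigma$ by a homeomorphism onto $B_\sigma$. This embeds $W$ topologically in $S^4$, so $\mathcal S$ has an integer solution. Hence $\mathrm{EMBED}_{3\to4}$ is undecidable. ∎

## References

- [AC] J. J. Andrews, M. L. Curtis, *Free groups and handlebodies*, Proc. Amer. Math. Soc. 16 (1965), 192–195.
- [ASk] A. Skopenkov, *Extendability of simplicial maps is undecidable*, arXiv:2008.00492.
- [CKMVW] M. Čadek, M. Krčál, J. Matoušek, L. Vokřínek, U. Wagner, *Extendability of continuous maps is undecidable*, Discrete Comput. Geom. 51 (2014).
- [CKV] M. Čadek, M. Krčál, L. Vokřínek, *Algorithmic solvability of the lifting-extension problem*, Discrete Comput. Geom. 57 (2017).
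- [dMRST] A. de Mesmay, Y. Rieck, E. Sedgwick, M. Tancer, *Embeddability in $\mathbb R^3$ is NP-hard*, arXiv:1708.07734.
- [FWZ] M. Filakovský, U. Wagner, S. Zhechev, *Embeddability of simplicial complexes is undecidable*, Proc. SODA 2020, 767–785.
- [Hi] M. W. Hirsch, *Immersions of manifolds*, Trans. Amer. Math. Soc. 93 (1959), 242–276.
- [KS] R. Karasev, A. Skopenkov, *Some 'converses' to intrinsic linking theorems*, arXiv:2008.02523.
- [Ma] Yu. Matiyasevich, *Enumerable sets are Diophantine*, Dokl. Akad. Nauk SSSR 191 (1970), 279–282.
- [MSk] M. Skopenkov, *Suspension theorems for links and link maps*, Proc. Amer. Math. Soc. 137 (2009), 359–369.
- [MSTW] J. Matoušek, E. Sedgwick, M. Tancer, U. Wagner, *Embeddability in the 3-sphere is decidable*, J. ACM 65 (2018), Article 5.
- [MTW] J. Matoušek, M. Tancer, U. Wagner, *Hardness of embedding simplicial complexes in $\mathbb R^d$*, J. Eur. Math. Soc. 13 (2011), 259–295.
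- [O] OpenAI, *Hilbert's tenth problem over the rational numbers*, preprint, 24 September 2026, github.com/openai/math.
- [RS] C. Rourke, B. Sanderson, *Introduction to Piecewise-Linear Topology*, Springer, 1972.
- [SS] J. Segal, S. Spież, *Quasi embeddings and embeddings of polyhedra in $\mathbb R^m$*, Topology Appl. 45 (1992), 275–282.
- [vK] E. R. van Kampen, *Komplexe in euklidischen Räumen*, Abh. Math. Sem. Univ. Hamburg 9 (1933), 72–78.
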